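\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\ex}{ex}
\title{Fast-Forwarding Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the endpoint of a long random walk can be sampled without paying for the steps of the walk. Consider any directed, weighted Markov chain with $m$ transitions that reaches an absorbing state in $\poly(m)$ expected steps. For every constant $\delta>0$, we construct an acyclic Markov chain with $O(m^{1+\delta})$ transitions that stops within $\polylog m$ steps. From every start state, the two chains have the same absorption distribution up to error $1/\poly(m)$. The construction takes $O(m^{1+\delta})$ work and polylogarithmic parallel time. It gives:
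\begin{itemize}
\item an oracle that returns the endpoint of a fresh, independent walk from any requested state in polylogarithmic time;
\item any $Q$ independent endpoints in $\tO(m^{1+\delta}+Q)$ work, or in polylogarithmically many rounds of Massively Parallel Computation (MPC) with that total space;
\item directed PageRank in MPC, with total space that depends only polylogarithmically on the jump probability and the accuracy.
\end{itemize}
The proof is elementary and uses no graph sparsifiers, expander decompositions or linear system solvers.
\end{abstract}

\section{Introduction}
Many applications of random walks need only the place where the walk stops. Personalized PageRank is the distribution of the last vertex before the first random jump. A Schur complement records where a walk first meets a set of terminals. Monte Carlo solvers average boundary values over the endpoints of walks. In each case the output of a walk is one word, however long the walk is.

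Łącki, Mitrović, Onak and Sankowski~\cite{LMOS} showed that independent walks of length $l$ in directed graphs can be generated in $\tO(\log^2\log n+\log^2 l)$ MPC rounds. Their method stitches short walks into long ones, so every step is still generated by some machine. The total space is polynomial in $l$, and for PageRank with jump probability $\eps$ it is polynomial in $1/\eps$. A Laplacian solver avoids this dependence, but it spends time linear in the graph on each start vertex. To sample one independent PageRank walk from every vertex of a sparse graph with $\eps=1/n$, both methods need quadratic time. We know of no earlier subquadratic algorithm for this task.

The focus of this work is on removing both costs at once. We prove that every absorbing Markov chain can be replaced by a slightly larger one in which all walks are short. The new chain is a fixed object that is accurate from every start state. It can therefore be reused for arbitrarily many independent samples, and any algorithm for short walks can be run on it.

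\subsection{Our Results}
We call an acyclic Markov chain a \emph{Markov network}, and its \emph{depth} is the length of its longest path. See Section~\ref{sec:prelim} for formal definitions.

\begin{theorem}\label{thm:main}
Consider an absorbing Markov chain with $m\ge2$ transitions whose expected absorption time from every state is at most $T$. Let $\alpha\in(0,1/2)$, let $\lambda=\log(mT/\alpha)$, and let $1\le h\le\log m$ be an integer. There is an algorithm that, with probability at least $1-\alpha$, constructs a Markov network of size $m^{1+1/h}\lambda^{O(h)}$ and depth $\lambda^{O(h)}$ with the following property. From every start state, the absorption distributions of the network and of the chain are at $\ell_1$ distance at most $\alpha$. The algorithm uses $m^{1+1/h}\lambda^{O(h)}$ work and $\lambda^{O(h)}$ parallel time.
\end{theorem}

For constant $h$ and $\lambda=O(\log m)$, this is the statement in the abstract. Taking $h\approx\sqrt{\log m/\log\lambda}$ instead gives size $m^{1+o(1)}$ and depth $m^{o(1)}$. The consequences below are stated for a constant $\delta>0$. The first is a sampler whose cost is almost linear in the size of its input and output.

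\begin{corollary}\label{cor:sample}
Suppose that $T,Q,1/\alpha\le\poly(m)$. After $O(m^{1+\delta})$ preprocessing, an absorption point from any given state can be sampled in $\polylog m$ time. The joint distribution of $Q$ such samples is within total variation distance $\alpha$ of that of $Q$ independent walks. In MPC, preprocessing and sampling take $\polylog m$ rounds, $\tO(m^{1+\delta}+Q)$ total space, and strongly sublinear space per machine.
\end{corollary}

Our next result concerns PageRank.

\begin{corollary}\label{cor:pr}
Let $G$ be a directed graph with $n$ vertices and $m$ edges, and let $\eps,\alpha\ge1/\poly(n)$. With high probability, a $(1+\alpha)$-approximate $\eps$-PageRank vector of $G$ can be computed in $\polylog n$ MPC rounds, using $O(m^{1+\delta})$ total space and strongly sublinear space per machine.
\end{corollary}

The space bound of~\cite{LMOS} is $\tO(m/\alpha^2+n^{1+o(1)}/(\eps^{3.5}\alpha^2))$. Their algorithm uses fewer rounds than ours and remains preferable when $\eps$ and $\alpha$ are constants. The two results also combine, so that the length of the walks affects the number of rounds only during preprocessing.

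\begin{corollary}\label{cor:batch}
In the setting of Corollary~\ref{cor:sample}, after preprocessing, a fresh batch of independent absorption points, one from every state, can be sampled in $\tO(\log^2\log m)$ MPC rounds and $O(m^{1+\delta})$ total space. The batch fails with probability $O(1/m)$.
\end{corollary}

\paragraph{Linear systems.} A network is also a linear circuit with nonnegative coefficients. We thus obtain a directed Laplacian solver that, once built, performs no subtractions.

\begin{corollary}\label{cor:inverse}
Let $P$ be a substochastic matrix with $m$ rows and nonzero entries in total, such that all row sums of $(I-P)^{-1}$ are at most $\poly(m)$. With high probability, in $O(m^{1+\delta})$ work and $\polylog m$ parallel time, one can construct a nonnegative linear circuit of size $O(m^{1+\delta})$ and depth $\polylog m$ whose matrix is entrywise within $1/\poly(m)$ of $(I-P)^{-1}$.
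\end{corollary}

\paragraph{Walks of fixed length.} Theorem~\ref{thm:main} covers hitting times and geometric lengths. It does not cover walks of exactly $l$ steps. For directed graphs, the corresponding statement about networks is false.

\begin{theorem}\label{thm:lower}
There is a directed graph with $O(n)$ vertices and edges such that every Markov network that reproduces its $n$-step transition matrix within $\ell_1$ error $n^{-9}$ per row has size $\Omega(n^{3/2})$.
\end{theorem}

\subsection{Previous Research}
\paragraph{Parallel random walks.} Teng~\cite{Teng} simulated walks in polylogarithmic time with polynomially many processors. Anari, Hu, Saberi and Schild~\cite{AHSS} extended this approach to the very long walks needed for sampling arborescences. Kapralov, Lattanzi, Nouri and Tardos~\cite{KLNT} generate many walks from chosen sources in MPC. As in~\cite{LMOS}, their total space is polynomial in the length.

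\paragraph{Shortcutting.} Jumping from the inside of a region to its boundary goes back to Muller's walk on spheres~\cite{Muller}. In undirected graphs, Kelner and Mądry~\cite{KM}, Mądry, Straszak and Tarnawski~\cite{MST}, and Schild~\cite{Schild} use such jumps to sample spanning trees. This line of work is the closest to ours. It is designed to extract the first visits of a single walk, and it relies on undirected metrics and Laplacian solvers. Theorem~\ref{thm:main} can also be viewed as a probabilistic analogue of hopsets~\cite{Cohen}. For directed reachability, Hesse~\cite{Hesse} showed that almost-linearly many shortcut edges cannot give polylogarithmic diameter.

\paragraph{Solvers and sparsifiers.} Directed Laplacian systems can be solved in almost-linear and nearly-linear time~\cite{CKP,CKK}, and undirected ones in polylogarithmic parallel time as well~\cite{PS}. Powers of directed walks can be sparsified~\cite{APPSV}. Sparsifiers have size polynomial in the inverse error. Solvers reach high accuracy by iterating with signed corrections, which does not give a sampler.

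\paragraph{Ideas that we build on.} The dichotomy between small nonexpanding sets and low rank appears in the work of Arora, Barak and Steurer~\cite{ABS}. Our potential argument is a form of Doob's crossing inequality. Splitting a regenerating part off a transition kernel is due to Athreya and Ney~\cite{AN} and to Nummelin~\cite{Num}. We find that part by adapting the dependent random choice argument of Gowers~\cite{Gowers}. Lowering the stopping rate gradually follows~\cite{CKP,LMOS}. The proof of Theorem~\ref{thm:lower} adapts Nechiporuk's bound for rectifier networks (see~\cite{JS}).

\section{Preliminaries}\label{sec:prelim}
Logarithms are binary. For a matrix $A$, we write $\|A\|$ for the largest $\ell_1$ norm of a row. If $A_i$ and $A_i'$ are substochastic, then
\begin{equation}\label{eq:hybrid}
\|A_1\cdots A_k-A_1'\cdots A_k'\|\le\sum_i\|A_i-A_i'\|.
\end{equation}
The \emph{excess} of a vector $\mu$ over a vector $\nu$ is $\ex(\mu,\nu)=\sum_u\max\{0,\mu(u)-\nu(u)\}$. It is increasing in $\mu$ and decreasing in $\nu$. As a function of the pair $(\mu,\nu)$, it is subadditive and positively homogeneous.

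An \emph{absorbing chain} has a set $V$ of states, a set $Z$ of terminals, and a stochastic matrix $P$ indexed by $V\times(V\cup Z)$. Its transitions are the nonzero entries of $P$. Its \emph{absorption matrix} $X$ has as $X(v,z)$ the probability that the walk from $v$ stops at $z$.

\begin{definition}
A \emph{network} is a directed acyclic graph with nonnegative edge weights, in which some sources are designated as inputs and some sinks as outputs. Entry $(v,z)$ of its \emph{matrix} is the sum, over all paths from input $v$ to output $z$, of the product of the weights on the path. Its \emph{size} is its number of nodes and edges. A network is \emph{Markov} if the weights leaving each non-output node sum to $1$. It has \emph{error} $e$ for a matrix $A$ if its matrix $\tilde A$ satisfies $\|\tilde A-A\|\le e$.
\end{definition}

Parallel and serial composition of networks add and multiply their matrices. We store networks in topologically ordered layers. The product of a network's matrix with a vector, on either side, can then be computed layer by layer. Up to logarithmic factors, the work is the size of the network and the parallel time is its depth.

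\begin{lemma}\label{lem:norm}
A network with error $e<1$ for a stochastic matrix can be turned into a Markov network with error $2e$, without increasing its size or depth.
\end{lemma}
\begin{proof}
Let $w(x)$ be the total weight of the paths from $x$ to the outputs. Delete the nodes with $w(x)=0$, and multiply the weight of each edge $xy$ by $w(y)/w(x)$. The result is Markov. The new factors telescope along paths, so row $v$ is divided by its sum $w(v)$. This changes the row by $|1-w(v)|\le e$.
\end{proof}

\subsection{The MPC Model}
Machines with $S$ words of space compute in synchronous rounds, sending and receiving at most $S$ words per round. The space is \emph{strongly sublinear} if $S=n^{c}$ for an arbitrarily small constant $c>0$. A step of a PRAM with $w$ processors and memory cells can be simulated in $O(\log_S w)$ rounds and $O(w)$ total space~\cite{GSZ}. It therefore suffices to bound work and parallel time.

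\subsection{PageRank}\label{sec:pr}
Let $G$ be a directed graph without dangling vertices. Add a terminal $\hat v$ for each vertex $v$. From $v$, move to $\hat v$ with probability $\eps$, and otherwise follow a random outgoing edge. This chain has $T=1/\eps$, and row $v$ of its absorption matrix is the personalized PageRank of $v$. The $\eps$-PageRank vector is the average of the rows. Each of its entries is at least $\eps/n$.

\subsection{Relevant Concentration Bounds}
We use two standard inequalities.
\begin{itemize}
\item (Chernoff) If a sum of independent variables in $[0,b]$ has mean at most $\mu$, then it exceeds $2\mu$ with probability at most $\exp(-\mu/(3b))$.
\item (McDiarmid) If a function of $k$ independent variables changes by at most $b$ when one variable changes, then it deviates from its mean by more than $\xi$ with probability at most $2\exp(-2\xi^2/(kb^2))$.
\end{itemize}

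\section{Overview of Our Techniques}
Fix a parameter $K=m^{\Theta(1/h)}$. We reduce the problem on a set of states to polylogarithmically many sequential calls on \emph{regions}, which are subsets at least $\sqrt K$ times smaller. The regions overlap only polylogarithmically. After $O(h)$ levels of recursion, this gives the bounds of Theorem~\ref{thm:main}.

Consider where the walk from $v$ is after a random time of mean $2^j$. Either this distribution is almost dominated by $K\pi$, for one fixed distribution $\pi$, or it has noticeable mass above $K\pi$. In the second case we can place $v$ deep inside a small region. The regions are level sets of random functions that are nearly supermartingales along the walk. A walk that starts deep in a region and leaves it causes a drop in a bounded potential. Hence it changes regions only polylogarithmically often in time $2^j$.

Going through the scales $j$ from large to small, we follow the walk with region calls until it is absorbed or its position is almost dominated by a multiple of one fixed distribution. We call this part of the walk a \emph{leg}.

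The walk may still consist of very many legs. However, we show that four consecutive legs contain a nonnegative matrix of rank $K^{O(1)}$ that carries a constant fraction of the probability. The walk therefore \emph{regenerates}: it passes through one of a few hubs and forgets where it came from. It suffices to simulate polylogarithmically many legs explicitly, and to store the absorption distribution of each hub. The containment must hold in every entry, because a small negative error would still prevent sampling.

Finally, both steps need to multiply vectors by the matrix that we are trying to build. We avoid this circularity by halving the stopping rate in stages. The network for one rate gives a somewhat deeper network for the next. We use the deeper network only to compute a new shallow one, and then discard it.

\section{Following the Walk Through Small Regions}\label{sec:regions}
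Replace the outgoing transitions of each state by a balanced binary tree. This preserves the absorption distributions. We may thus assume that each state has at most two successors, that $|V|\le m$, and that the expected absorption time is at most $T'=(T+1)(\log m+2)$. Set
\[
J=\lceil\log(16T'/\alpha)\rceil,\qquad H=240h,\qquad \Lambda=\lceil c_0\lambda^2\rceil,\qquad K=\max\{\Lambda^8,\lfloor m^{2/H}\rfloor+1\}.
\]
Since $J,H=O(\lambda)$, we can choose the constant $c_0$ so that $J+1\le\Lambda/40$ and
\begin{equation}\label{eq:slack}
(mT/\alpha)^{O(1)}\cdot(4^J\Lambda)^{O(H)}\le2^{\Lambda/8}
\end{equation}
for all the absolute constants that arise below.

It is convenient to use continuous time. Let $(Y_t)$ jump according to $P$ at rate $1$. Independently, let \emph{marks} arrive as a Poisson process of rate $1$. Each mark has an independent rank, which is at least $j$ with probability $2^{-j}$ for $j=0,1,\dots$. A \emph{$j$-mark} is a mark of rank at least $j$.

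For $U\subseteq V$, let $\partial U$ be the set of successors of $U$ that lie outside $U$. Thus $|\partial U|\le2|U|$. Start $Y$ at $v\in U$ and stop it when it leaves $U$ or a $j$-mark occurs. Let
\[
X_{U,j}=[\,R_j\mid B_j\,]
\]
be the stochastic matrix of the stopping position. The columns of $R_j$ are indexed by $U$ and correspond to stopping by a mark. Those of $B_j$ are indexed by $\partial U$. We will build networks for all $X_{U,j}$ with $0\le j\le J$.

\subsection{Covering the States}
Algorithm~\ref{alg:cover} constructs the regions of scale $j$.

\begin{algorithm}[ht]
\caption{\textsc{Cover}: given a Markov network for $X_{U,j}$ with matrix $[\tilde R\mid\tilde B]$, find the regions of scale $j$.}\label{alg:cover}
\begin{algorithmic}[1]
\State Let $s(u)=\sum_{v}\tilde R(v,u)$ and $\pi_j(u)=(1+s(u))/\sum_{w}(1+s(w))$ for $u\in U$.
\For{$i=1,\dots,K$ in parallel}
\State For each $u\in U$ and each $\theta\in\{1,\frac12,\frac14,\dots\}$ with $\theta\ge K\pi_j(u)/2$, draw an independent bit $\chi_{i,u,\theta}$ of mean $\Lambda^2\theta/K$.
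\State Let $g_i(u)=\sum_\theta4\chi_{i,u,\theta}/\theta$, \ $\tilde f_i=\tilde Rg_i$, \ and $U_i=\{v\in U:\tilde f_i(v)\ge1\}$.
\EndFor
\State Call $v$ \emph{covered} if $\tilde f_i(v)\ge4$ for some $i$. The \emph{region of $v$} is $U_i$ for the least such $i$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:cover}
Suppose that the network given to \textsc{Cover} has error at most $2^{-\Lambda/2}$. With probability at least $1-(3|U|+K)e^{-\Lambda/4}$, the following hold.
\begin{enumerate}
\item[(A)] Each $U_i$ has at most $|U|/\sqrt K$ states, and $\sum_i|U_i|\le\Lambda^4|U|$.
\item[(B)] Every uncovered $v\in U$ satisfies $\ex(R_j(v,\cdot),K\pi_j)\le1/\Lambda$.
\item[(C)] Let a \emph{move} from a covered state run $Y$ until it leaves the region of that state or a $(j+1)$-mark occurs. Starting from any state, make moves until $Y$ is outside $U$, or $Y$ is at an uncovered state, or a $(j+1)$-mark has occurred. The expected number of moves is at most $\Lambda^4$.
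\end{enumerate}
\end{lemma}
\begin{proof}
Since $\sum_us(u)\le|U|$, we have $\pi_j(u)\ge(1+s(u))/(2|U|)$. Hence every admissible $\theta$ is at least $1/|U|$, and each $u$ has at most $\Lambda$ admissible values. It follows that
\[
g_i(u)\le8|U|\qquad\text{and}\qquad\E g_i(u)\le4\Lambda^3/K.
\]
Let $f_i=R_jg_i$, extended by zero outside $U$. Then $|f_i-\tilde f_i|\le8|U|2^{-\Lambda/2}\le1$ on $U$.

\paragraph{Property (A).} We have $|U_i|\le\sum_v\tilde f_i(v)=\sum_{u,\theta}4s(u)\chi_{i,u,\theta}/\theta$. The terms are independent, each is at most $16|U|/K$, and the sum has mean at most $4\Lambda^3|U|/K$. By the Chernoff bound, $|U_i|\le8\Lambda^3|U|/K$ except with probability $e^{-\Lambda^3/12}$. Both claims follow, because $8\le\Lambda$ and $\Lambda^4\le\sqrt K$.

\paragraph{Property (B).} Fix $v$, and call $u$ \emph{heavy} if $\tilde R(v,u)>K\pi_j(u)$. For a heavy $u$, let $\theta_u$ be the largest power of two that is at most $\tilde R(v,u)$. This value is admissible. If $\chi_{i,u,\theta_u}=1$ for some $i$, then $\tilde f_i(v)\ge4$ and $v$ is covered.

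Suppose that the heavy entries of row $v$ sum to at least $1/(2\Lambda)$. Then $v$ is uncovered with probability at most $\exp(-\Lambda^2\sum_u\theta_u)\le e^{-\Lambda/4}$. Outside these events, every uncovered row of $\tilde R$ has excess less than $1/(2\Lambda)$. Passing from $\tilde R$ to $R_j$ adds at most $2^{-\Lambda/2}\le1/(2\Lambda)$.

\paragraph{Property (C).} Let $\phi_i=\min\{f_i,3\}$ and $\Phi=\sum_i\phi_i$. For each $v$, the terms $\phi_i(v)$ are independent and their sum has mean at most $4\Lambda^3$. By the Chernoff bound, $\Phi\le M:=8\Lambda^3$ everywhere, except with probability $|U|e^{-4\Lambda^3/9}$. Fix such an outcome.

Let $q=2^{-j}$. Conditioning on the first jump or $j$-mark gives $(1+q)f_i=qg_i+Pf_i$ on $U$. Therefore
\[
P\phi_i\le\min\{Pf_i,3\}\le(1+q)\phi_i\qquad\text{on }U.
\]
Consider a move from a covered state $v$ with region $U_i$, and let $\sigma$ be its duration. The function $\Psi=\Phi-\phi_i$ satisfies $(P-I)\Psi\le qM$ on $U$. Dynkin's formula gives $\E\Psi(Y_\sigma)\le\Psi(v)+qM\,\E\sigma$. Moreover, $\phi_i(v)=3$ is the largest possible value of $\phi_i$, while $\phi_i\le2$ outside $U_i$. Hence
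\[
\E\Phi(Y_\sigma)\le\Phi(v)-\Pr[Y_\sigma\notin U_i]+qM\,\E\sigma.
\]
Sum this over the first $k$ moves and let $k\to\infty$. The total duration is at most the time of the first $(j+1)$-mark, whose mean is $2/q$. So the expected number of moves that end by leaving their region is at most $M+2M$. At most one move ends by a mark, and $3M+1\le\Lambda^4$.
\end{proof}

\subsection{Legs}
Fix $j\ge1$, and suppose that covers of $U$ satisfying Lemma~\ref{lem:cover} are available at scales $0,\dots,j-1$. Algorithm~\ref{alg:leg} defines a stopping time of the marked walk.

\begin{algorithm}[ht]
\caption{\textsc{Leg}: run one leg of the walk for $X_{U,j}$.}\label{alg:leg}
\begin{algorithmic}[1]
\For{$i=j,j-1,\dots,1$} \Comment{Phase $i$}
\While{the current state is covered at scale $i-1$}
\State Run $Y$ until it leaves the scale-$(i-1)$ region of this state or an $i$-mark occurs.
\State If $Y$ has left $U$ or an $i$-mark has occurred, return the current state.
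\EndWhile
\EndFor
\State Run $Y$ until it leaves $U$ or a mark occurs, and return the current state. \Comment{Phase $0$}
\end{algorithmic}
\end{algorithm}

A leg is \emph{final} if it ends by leaving $U$ or by a $j$-mark. Let $D(v,w)$ be the probability that the leg from $v$ is final and ends at $w$. Let $C(v,w)$ be the probability that it is not final and ends at $w$. No leg runs past a $j$-mark or past the exit from $U$. By the strong Markov property,
\begin{equation}\label{eq:leg}
X_{U,j}=D+CX_{U,j}.
\end{equation}

\begin{lemma}\label{lem:spread}
Let $\pi=\frac1j\sum_{i<j}\pi_i$ and $\kappa=K\Lambda$. Then $\ex(C(v,\cdot),\kappa\pi)\le1/40$ for all $v\in U$.
\end{lemma}
\begin{proof}
A leg that is not final ends in a phase $i<j$, at the first $i$-mark since that phase began. Phase $i$ can begin only at a state that is uncovered at scale $i$. Hence $C(v,\cdot)\le\sum_{i<j}\rho_iR_i$, where $\rho_i$ is a subprobability vector supported on such states. By Lemma~\ref{lem:cover}(B) and subadditivity, $\ex(\rho_iR_i,K\pi_i)\le1/\Lambda$. Summing over $i$ bounds the excess over $Kj\pi\le\kappa\pi$ by $j/\Lambda\le1/40$.
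\end{proof}

\begin{lemma}\label{lem:legnet}
Suppose that for each $1\le i\le j$ and each nonempty region $U'$ of scale $i-1$ we have a Markov network for $X_{U',i}$ with error at most $e'$. Then we can build a network with a substochastic matrix $[\tilde C\mid\tilde D]$ that has error at most $\Lambda^6(e'+2^{-\Lambda})$ for $[C\mid D]$. It consists of $\Lambda^{O(1)}$ layers, each of which has $O(|U|)$ new nodes and edges and at most one copy of each given network.
\end{lemma}
\begin{proof}
Unroll each phase into $2\Lambda^5$ moves, with a copy of $U$ before and after each move. In phase $i\ge1$, connect each uncovered state to its first copy in the next phase. Connect each covered state to its input in a copy of the network of its region $U'$. An output $w$ of that network is connected as follows.
\begin{itemize}
\item If $w\in U\setminus U'$, it leads to $w$ in the next copy of $U$.
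\item If $w\in\partial U$, it leads to the final output $w$.
\item If $w\in U'$, an $i$-mark has occurred. It leads to the final output $w$ with weight $2^{i-j}$, and to the non-final output $w$ with weight $1-2^{i-j}$.
\end{itemize}
In phase $0$, a move is the next jump or mark, each of which comes first with probability $1/2$. Its outcomes are connected in the same way. Mass that needs more than $2\Lambda^5$ moves in one phase is dropped.

By Lemma~\ref{lem:cover}(C) and Markov's inequality, a phase ends within $2\Lambda^4$ moves with probability at least $1/2$, from any state. The same holds for phase $0$. So with exact region networks, each phase drops mass at most $2^{-\Lambda}$. By~\eqref{eq:hybrid}, using the given networks instead costs at most $e'$ per move. There are at most $\Lambda/40$ phases.
\end{proof}

\section{Regeneration}
We now show that a matrix whose rows are almost dominated by one vector has a large nonnegative part of low rank in its fourth power.

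\begin{lemma}\label{lem:regen}
Let $A$ be a substochastic $U\times U$ matrix, let $\pi$ be a positive probability vector, and let $\kappa\ge1$. Suppose that $\ex(A(v,\cdot),\kappa\pi)\le1/20$ for all $v$. There is an algorithm that finds nonnegative matrices $F$ and $G$, of dimensions $|U|\times N$ and $N\times|U|$ with $N=O(\kappa^{40}\Lambda)$, such that with probability at least $1-2|U|^2e^{-2\Lambda/3}$,
\[
FG\le A^4\ \text{ entrywise}\qquad\text{and}\qquad\|A^4-FG\|\le4/5.
\]
It uses $O(N)$ parallel products of $A$ with vectors. The rest of the computation takes $O(|U|N^3)$ arithmetic operations and $O(\log(|U|N))$ parallel steps.
\end{lemma}
\begin{proof}
Let $c(v,u)=\min\{1,A(v,u)/(\kappa\pi(u))\}$ and $\bar A(v,u)=\kappa\pi(u)c(v,u)$. Then $0\le\bar A\le A$, and $\|A^4-\bar A^4\|\le1/5$ by~\eqref{eq:hybrid}. Also,
\[
\bar A^4(v,w)=\kappa^4\pi(w)\,p(v,w),\qquad\text{where}\quad p(v,w)=\E_{a,u,b\sim\pi}\,c(v,a)c(a,u)c(u,b)c(b,w).
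\]
Set $\gamma=1/(20\kappa^4)$, $\beta=\gamma^3/2$, $\xi=\gamma^5/8$ and $N=\lceil\Lambda/\xi^2\rceil$.

\paragraph{Sampling hubs.} Draw three independent lists of $N$ samples from $\pi$, one for each of $a$, $u$ and $b$. We write $\hE$ for averages over these lists, and call the entries of the middle list \emph{hubs}. Define
\[
x_u(v)=\hE_a\,c(v,a)c(a,u),\qquad y_u(w)=\hE_b\,c(u,b)c(b,w),\qquad\hat p(v,w)=\hE_u\,x_u(v)y_u(w).
\]
The mean of $\hat p(v,w)$ is $p(v,w)$, and one sample affects it by at most $1/N$. By McDiarmid's inequality, with the stated probability $|\hat p-p|\le\xi$ for all pairs. Assume this from now on.

\paragraph{Discarding bad hubs.} Let $k(a,b)=\hE_u\,c(a,u)c(u,b)$ and
\[
z_u=\hE_{a,b}\,c(a,u)c(u,b)\,\mathbf 1[k(a,b)<\beta].
\]
Then $\hE_uz_u=\hE_{a,b}\,k(a,b)\mathbf 1[k(a,b)<\beta]\le\beta$. Call a hub $u$ \emph{good} if $z_u\le\gamma^2/2$. By Markov's inequality, at most a $\gamma$ fraction of the hubs are not good. Splitting the pairs $(a,b)$ according to whether $k(a,b)<\beta$, we get for every hub $u$ and all $v,w$ that
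\begin{equation}\label{eq:gap}
x_u(v)y_u(w)\le z_u+\hE_{a,b}\,c(v,a)\frac{k(a,b)}{\beta}c(b,w)=z_u+\frac{\hat p(v,w)}{\beta}.
\end{equation}
Obtain $x_u'$ and $y_u'$ from $x_u$ and $y_u$ by setting all entries below $\gamma$ to zero. If $u$ is not good, set $x_u'=0$ entirely. Let $r(v,w)=\hE_u\,x_u'(v)y_u'(w)$. All factors lie in $[0,1]$, so $\hat p-3\gamma\le r\le\hat p$.

\paragraph{Entrywise domination.} Suppose that $r(v,w)>0$. Then some good hub has $x_u(v)y_u(w)\ge\gamma^2$, and~\eqref{eq:gap} gives $\hat p(v,w)\ge\beta\gamma^2/2=2\xi$. Hence $p\ge\hat p-\xi\ge\hat p/2\ge r/2$ at $(v,w)$. The inequality $p\ge r/2$ is trivial when $r(v,w)=0$. Since also $r\ge p-4\gamma$, for all pairs we have
\[
0\le p-r/2\le p/2+2\gamma.
\]
Put $F(v,u)=x_u'(v)$ and $G(u,w)=\kappa^4\pi(w)y_u'(w)/(2N)$. Then $(FG)(v,w)=\kappa^4\pi(w)r(v,w)/2$, so $FG\le\bar A^4\le A^4$. Moreover,
\[
\|A^4-FG\|\le\tfrac15+\tfrac12\|\bar A^4\|+2\gamma\kappa^4\le\tfrac15+\tfrac12+\tfrac1{10}=\tfrac45.
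\]
The computation needs only the rows and columns of $A$ at the $3N$ sampled states.
\end{proof}

\section{Constructing the Network}
We now combine the two ingredients. Fix $U$, and let $\mathcal N_{j-1}$ be a Markov network for $X_{U,j-1}$, with matrix $[\tilde R\mid\tilde B]$ and error $e_{j-1}$. A $(j-1)$-mark is a $j$-mark with probability $1/2$, so
\[
X_{U,j}=[\tfrac12R_{j-1}\mid B_{j-1}]+\tfrac12R_{j-1}X_{U,j}.
\]
Chaining $\Lambda$ copies of $\mathcal N_{j-1}$ gives a network with the substochastic matrix
\begin{equation}\label{eq:crude}
X'=\sum_{t<\Lambda}(\tfrac12\tilde R)^t\,[\tfrac12\tilde R\mid\tilde B].
\end{equation}
The infinite sum satisfies the same equation as $X_{U,j}$, with $\tilde R$ and $\tilde B$ in place of $R_{j-1}$ and $B_{j-1}$. Subtracting the two equations shows that its error $e$ satisfies $e\le e_{j-1}+e/2$. Therefore
\begin{equation}\label{eq:crudeerr}
\|X'-X_{U,j}\|\le2e_{j-1}+2^{-\Lambda}.
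\end{equation}

\begin{algorithm}[ht]
\caption{\textsc{FastForward}$(U)$: build Markov networks $\mathcal N_j$ for $X_{U,j}$, for all $0\le j\le J$.}\label{alg:main}
\begin{algorithmic}[1]
\State Build $\mathcal N_0$ by unrolling the first $\Lambda$ jumps or marks, and apply Lemma~\ref{lem:norm}.
\For{$j=1,\dots,J$}
\State Run \textsc{Cover} on $\mathcal N_{j-1}$ to obtain the regions of scale $j-1$.
\State Call \textsc{FastForward} on all nonempty regions of scale $j-1$ in parallel.
\State Build the leg network $[\tilde C\mid\tilde D]$ of Lemma~\ref{lem:legnet}, and the network $X'$ of~\eqref{eq:crude}.
\State Apply Lemma~\ref{lem:regen} to $\tilde C$, with $\pi$ and $\kappa$ from Lemma~\ref{lem:spread}. Let $W=\tilde C^4-FG$ and $k=4\Lambda$.
\State For $0\le i<k$, compute the explicit matrices $F_i=W^iF$ and $G_i=G\,\tilde C^{4(k-1-i)}X'$.
\State Build a network for $\sum_{t<4k}\tilde C^t\tilde D+\sum_{i<k}F_iG_i$, and apply Lemma~\ref{lem:norm} to obtain $\mathcal N_j$.\label{line:new}
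\EndFor
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} is the full construction. In Line~\ref{line:new}, the first sum is a chain of $4k$ leg networks. The second is a network of depth two with $kN$ middle nodes. Its weights are nonnegative because $W\ge0$. The matrix $W$ is never formed, and is only applied to vectors. The networks $X'$ and $\mathcal N_{j-1}$ are not part of $\mathcal N_j$, so size and depth do not compound over the scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We run \textsc{FastForward}$(V)$, and abort if it exceeds the resource bounds below. First assume that all applications of Lemmas~\ref{lem:cover} and~\ref{lem:regen} succeed. Since $K^{H/2}>m$, Lemma~\ref{lem:cover}(A) shows that the recursion has at most $H$ levels. The regions of a call on $U$, over all scales, have total size at most $\Lambda^5|U|$. So the sets in all calls have total size $m\Lambda^{O(H)}$.

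\paragraph{Accuracy.} Consider a call whose recursive calls have error at most $e'$, and write $X_j=X_{U,j}$. Expanding $(W+FG)^k$ by the first occurrence of $FG$ gives
\[
\tilde C^{4k}=W^k+\sum_{i<k}W^iFG\,\tilde C^{4(k-1-i)}.
\]
Hence the matrix in Line~\ref{line:new} equals
\[
\Big(\sum_{t<4k}\tilde C^t\tilde D+\tilde C^{4k}X'\Big)-W^kX'.
\]
By~\eqref{eq:leg}, we have $X_j=\sum_{t<4k}C^tD+C^{4k}X_j$. Replace the $4k$ legs one at a time, and then replace $X_j$ by $X'$. By~\eqref{eq:hybrid}, Lemma~\ref{lem:legnet} and~\eqref{eq:crudeerr}, the expression in parentheses is within
\[
16\Lambda^7(e'+2^{-\Lambda})+2e_{j-1}+2^{-\Lambda}
\]
of $X_j$. Also, $\|W^kX'\|\le(4/5)^{4\Lambda}\le2^{-\Lambda}$. Lemma~\ref{lem:norm} doubles the error. We allow an additional $2^{-\Lambda}$ for rounding, and obtain
\[
e_0\le3\cdot2^{-\Lambda},\qquad e_j\le4e_{j-1}+\Lambda^8(e'+2^{-\Lambda}).
\]
Thus $e_j\le4^{J+1}\Lambda^8(e'+2^{-\Lambda})$. By induction over the $H$ levels and by~\eqref{eq:slack}, every network has error at most
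\[
(2\cdot4^{J+1}\Lambda^8)^H\,2^{-\Lambda}\le2^{-\Lambda/2}.
\]
In the order in which the algorithm runs, this verifies the hypothesis of each application of Lemma~\ref{lem:cover}. It also shows that each leg network has error at most $1/40$. Together with Lemma~\ref{lem:spread}, this verifies the hypothesis of Lemma~\ref{lem:regen}.

Finally, a $J$-mark precedes absorption with probability at most $2^{-J}T'\le\alpha/16$. So the block $B_J$ of $X_{V,J}$ is within $\alpha/16$ of $X$. We delete the outputs of $\mathcal N_J$ that lie in $V$ and apply Lemma~\ref{lem:norm}. The resulting error is at most $\alpha/8+2\cdot2^{-\Lambda/2}\le\alpha/2$.

\paragraph{Size and depth.} Each $\mathcal N_j$ consists of $\Lambda^{O(1)}$ copies of each region network and $|U|N\Lambda^{O(1)}$ further nodes and edges. A path meets $\Lambda^{O(1)}$ region networks and $\Lambda^{O(1)}$ other edges. By induction, $\mathcal N_j$ has size $|U|N\Lambda^{O(H)}$ and depth $\Lambda^{O(H)}$.

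\paragraph{Work and parallel time.} Apart from its recursive calls, a call on $U$ performs $N\Lambda^{O(1)}$ vector products with such networks, of which only $\Lambda^{O(1)}$ are sequential. Including Lemma~\ref{lem:regen}, its work is $|U|N^3\Lambda^{O(H)}$. We have
\[
N^3\le K^{120}\Lambda^{O(1)}\le m^{240/H}\Lambda^{O(1)}=m^{1/h}\Lambda^{O(1)}.
\]
The total work is therefore $m^{1+1/h}\lambda^{O(h)}$, and the size obeys the same bound. Each call makes $J$ sequential batches of recursive calls, so the parallel time is $J^H\Lambda^{O(H)}=\lambda^{O(h)}$.

\paragraph{Success probability.} There are $m\Lambda^{O(H)}$ applications of Lemmas~\ref{lem:cover} and~\ref{lem:regen}, each with fresh randomness. By~\eqref{eq:slack} and the union bound, they all succeed with probability at least $1-\alpha/2$.

\paragraph{Precision.} Round the probabilities of the binary chain to multiples of $2^{-2\Lambda}$, keeping it stochastic. This changes $X$ by $O(T'2^{-2\Lambda})$ and at most doubles the expected absorption time. Both effects fit in the remaining error $\alpha/2$. Round each Markov network in the same way as soon as it is built. By~\eqref{eq:slack} its size is at most $2^{\Lambda/4}$, so this adds error at most $2^{-\Lambda}$, as allowed above.

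In Lemma~\ref{lem:regen}, round the values $c(v,u)$ down to multiples of $2^{-2\Lambda}$. The proof uses only $0\le\bar A\le A$ and $\|A-\bar A\|\le1/20$, and our application has ample slack in the latter. All other quantities are computed exactly, as rationals with $\Lambda^{O(H)}$ bits. Random choices use $O(\Lambda)$ bits each, which changes the success probability by less than $\alpha/2$ in total. Hence the stated bounds also hold for bit operations.
\end{proof}

\section{Applications}
In each proof we apply Theorem~\ref{thm:main} with a constant $h\ge2/\delta$. Since $\lambda=O(\log m)$, the size and work are $O(m^{1+\delta/2}\polylog m)$. The MPC bounds follow from the PRAM simulation~\cite{GSZ}.

\begin{proof}[Proof of Corollary~\ref{cor:sample}]
Build the network with accuracy $\alpha/(2Q)$, and store prefix sums of the outgoing weights at each node. To sample, walk from the requested input to an output, using a binary search at each step. Once the network is fixed, different samples use independent randomness. The error in total variation is at most the failure probability of the construction plus the sum of the $Q$ individual errors, which is at most $\alpha$. All samples can be drawn in parallel.
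\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pr}]
Build the network for the chain of Section~\ref{sec:pr} with accuracy $\alpha\eps/(2n)$, and multiply its matrix by the uniform distribution. Every entry of PageRank is at least $\eps/n$, so every entry is estimated within a factor of $1\pm\alpha/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:batch}]
The weights of the network are multiples of $2^{-2\Lambda}$. A distribution on $d$ outcomes with such probabilities is generated by a tree of fair coin tosses with depth at most $2\Lambda$ and $O(d\Lambda)$ nodes: put a leaf at depth $i$ for each outcome whose $i$-th binary digit is $1$. Replace each node by its tree and add self-loops to the outputs. This gives an unweighted directed graph of size $n'=\tO(m^{1+\delta/2})$, which we may pad so that $n'\ge m$. In it, a walk of length $l=\polylog m$ from an input ends at an output with the distribution given by the network.

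By~\cite[Theorem~2]{LMOS}, in a directed graph of size $n'$, one independent walk of polylogarithmic length from every vertex can be sampled in $\tO(\log^2\log n')$ rounds and $(n')^{1+o(1)}$ total space, with failure probability $O(1/n')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inverse}]
Let $T=\|(I-P)^{-1}\|$, or any polynomial upper bound on it. Let $\alpha$ be the desired accuracy and $q=\alpha/(2T^2)$. From $v$, move according to $P/(1+q)$, move to a terminal $\hat v$ with probability $q/(1+q)$, and send the remaining probability to one extra terminal. On the terminals $\hat v$, the absorption matrix is $q((1+q)I-P)^{-1}$. By the resolvent identity,
\[
\|(I-P)^{-1}-((1+q)I-P)^{-1}\|\le qT^2=\alpha/2.
\]
Build the network with accuracy $\alpha q/2$, and scale its outputs by $1/q$.
\end{proof}

\section{Lower Bound}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n$ be large. Take a Sidon set $\mathcal D\subseteq\{1,\dots,n\}$ of size $\Theta(\sqrt n)$~\cite{ET}, that is, a set in which every nonzero difference occurs at most once. The graph has a path $a_n\to\dots\to a_1$, a path $b_1\to\dots\to b_{2n}$ that ends in a self-loop, and an edge $a_1\to b_d$ for each $d\in\mathcal D$. After $n$ steps from $a_i$, the walk is uniform on $S_i=\{b_{d+n-i}:d\in\mathcal D\}$. Two different sets $S_i$ share at most one vertex.

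Consider a Markov network with error $n^{-9}$ and size at most $n^2$. Say that a node $x$ \emph{sees} the input $a_i$ if the walk from $a_i$ visits $x$ with probability at least $n^{-4}$. Say that $x$ sees an output $z$ if the walk from $x$ ends at $z$ with probability at least $n^{-4}$. If $x$ sees both $a_i$ and $z$, then entry $(a_i,z)$ of the network is at least $n^{-8}$, so $z\in S_i$. Hence a node that sees two outputs sees at most one of the inputs $a_i$.

Fix $i$ and $z\in S_i$. The paths from $a_i$ to $z$ have total weight at least $1/(2n)$. Those through a node that fails to see $a_i$ or $z$ have total weight at most $n^2\cdot n^{-4}$. So on some path from $a_i$ to $z$, every node sees both. Its first node sees at least two outputs, and its last node sees only $z$. The path thus contains an edge $xy$ such that $x$ sees at least two outputs and $y$ sees only $z$. Then $x$ determines $i$ and $y$ determines $z$. The network therefore has at least $n|\mathcal D|=\Omega(n^{3/2})$ edges.
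\end{proof}

\end{document}
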